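\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=0.8in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\CR}{CR}

\title{Every curve in the planar Brownian trace takes every shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

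\begin{abstract}
We show that every curve in the trace of a planar Brownian motion contains, up to similarity and an arbitrarily small error, a copy of every planar continuum. In particular, the trace contains no directed path, no graph of a continuous function, no $C^1$ arc and no quasi-arc. This extends Pemantle's theorem \cite{Pem} that it contains no line segment, and gives the Brownian counterpart of a theorem of Chayes, Pemantle and Peres \cite{CPP} on fractal percolation. The proof is an induction on a boundary height, a notion suggested by the height gap of Jego, Lupu and Qian \cite{JLQ}. It also applies to first passage sets of the Gaussian free field and to loop-soup clusters, including critical ones.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the nineties, Pemantle \cite{Pem} proved that the trace of a planar Brownian motion contains no line segment. The trace does contain curves that are much simpler than the path itself, such as its outer boundary, of dimension $4/3$ \cite{LSW}, and a loop-erasure, of dimension $5/4$ \cite{Zhan}; see also \cite{Cai}. How regular such a curve can be is an old question, studied by Burdzy \cite{Bur} and listed among the open problems of \cite{MP}. Chayes, Pemantle and Peres \cite{CPP}, extending \cite{Cha}, proved that a fractal percolation of zero area has no directed crossing, that is, no crossing which moves only up, down and to the right. Their theorem covers a fractal percolation which hits the same deterministic sets as the Brownian trace \cite{Per}, but it does not transfer to the trace. To our knowledge it has remained open whether the trace contains a directed path, or even a Lipschitz graph or a $C^1$ arc. The main result of this article is that it does not and that, more generally, no curve in the trace can avoid any given shape.

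\medskip

A \emph{continuum} is a compact connected subset of $\C$ with at least two points. We call a continuum $C$ \emph{universal} if, for every continuum $S$ and every $\eps>0$, there are a continuum $C'\subset C$ and a similarity $s(z)=\alpha z+\beta$ such that the Hausdorff distance between $s(C')$ and $S$ is less than $\eps$. Let $(\Pc_t)_{t\ge0}$ be a planar Brownian motion.

\begin{theorem}\label{T:intro}
Almost surely, every continuum contained in $\Pc([0,\infty))$ is universal. The same holds for every continuum of $\D$ contained in the closure of a cluster of a Brownian loop soup in the unit disc $\D$ with central charge $c\le1$.
\end{theorem}

We call a continuum \emph{directed} if, for some direction, its intersection with every line of that direction is connected or empty. Directed paths and graphs of continuous functions are directed, and so are short pieces of $C^1$ arcs. An arc is a \emph{quasi-arc} if the diameter of each subarc is at most a constant times the distance between its endpoints.

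\begin{corollary}\label{C:intro}
\begin{enumerate}[(i)]
\item Almost surely, $\Pc([0,\infty))$ contains no directed continuum and no quasi-arc.
\item Let $\ell_n$ be the largest diameter of a nearest-neighbour path which never steps to the left and whose vertices are all visited by a simple random walk on $\mathbb Z^2$ in its first $n$ steps. Then $\ell_n/\sqrt n\to0$ in probability.
\end{enumerate}
\end{corollary}

These statements hold for all curves at once, including curves chosen after looking at the whole path. They do not decide whether the trace contains a rectifiable arc, since such an arc can have universal subarcs everywhere.

\paragraph{Height gaps of Brownian motion and of the free field}

Jego, Lupu and Qian \cite{JLQ} prove that the occupation measure of $\Pc$ has boundary value $5/\pi$ on the inner side of the outer boundary. They condition on all or part of this boundary and uniformise the remaining domain. What is left is a conformally invariant family of Brownian excursions, whose constant mean occupation density plays the role of a height. Our argument resembles theirs: explore a piece of boundary, uniformise, recover a constant height, and follow a first moment. We make the height an induction parameter. The value $5/\pi$ is not needed.

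A single path offers only one height, so we add more paths. Take a Poisson cloud of excursions with mean occupation density proportional to $v^2$, together with the critical loop-soup clusters that it meets. Aru, Lupu and Sep\'ulveda \cite{ALS1,ALS2} identify this set with the first passage set of a Gaussian free field with boundary value $v$. The level lines of that field provide boundaries at every height, across which the height jumps by the constant $2\lambda$ of Schramm and Sheffield \cite{SS}. Level sets of the free field were used in \cite{APP} to disconnect its thick points.

\paragraph{Ideas of the proof}

Fix a thin tube $T$, and call a continuum $T$-free if it runs through no conformal copy of $T$. We prove by induction on $v$ that $T$-free continua in the first passage set cannot approach a boundary of height $v$.

Suppose this is known for $v$, and let the boundary height be slightly larger. A level line with value $v$ on its outer side then acts as a wall for $T$-free continua. To leave a small boundary interval, such a continuum has to travel between two walls grown from the ends of the interval. The conformal width of this channel is almost a martingale (Lemma \ref{L:moment}), which corresponds to an escape probability with exponent close to $1$. This is exactly the borderline for a union bound over the boundary.

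At each scale, however, the two walls have a fixed positive probability of running side by side along a copy of $T$ (Proposition \ref{P:steer}). This closes the channel to $T$-free continua and pushes the exponent strictly above $1$, much as an essential enhancement shifts a critical point in \cite{AG}. The gain does not depend on $v$, so the induction reaches every height. Finally, level lines at large heights separate any two points.

\paragraph{Organisation of the paper}
\begin{itemize}
\item Section \ref{S:setup}: We introduce tubes, recall the results on the free field that we use, and state a version of Theorem \ref{T:intro} for first passage sets (Theorem \ref{T:main}).
\item Section \ref{S:conditioning}: We condition on a portion of a level line and describe one round of the exploration.
\item Section \ref{S:proof}: We reduce the theorems to a statement about the boundary, and prove it by induction on the height.
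\end{itemize}

\section{Setup and preliminaries}\label{S:setup}

This section fixes the vocabulary and states Theorem \ref{T:main}. It ends with some deterministic facts about Loewner chains.

\medskip
\noindent\textbf{Continua and tubes.}
We often use \emph{boundary bumping} \cite[Chapter V]{Nad}: if a continuum $C$ is not contained in a closed set $F$, then every component of $C\cap F$ meets $\partial F$. In particular, if $D$ is a domain, $z\in C\cap D$ and $C\not\subset D$, there is an increasing sequence of continua in $C\cap D$ which contain $z$ and leave every compact subset of $D$.

Let $Q=[-1,2]\times[1,2]$, viewed as a subset of the upper half plane $\Hb$.

\begin{definition}
A \emph{tube} $T$ is the image of $Q$ under an orientation-preserving smooth embedding into $\Hb$. Its \emph{ends} are the images of the two horizontal sides. A set \emph{crosses} $T$ if it contains a continuum which lies in $T$ and meets both ends. A continuum $C$ in a domain $D$ is \emph{$T$-free in $D$} if there is no univalent map $f:\Hb\to D$ such that $C$ crosses $f(T)$.
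\end{definition}

This property is conformally invariant, and it passes to subcontinua and to subdomains containing the continuum. The $T$-free continua form a $G_\delta$ set for the Hausdorff topology. The events below are therefore obtained by countable operations from analytic sets, and are measurable after completion. By the disc theorem \cite[Chapter 8]{Hir}, the embedding that defines $T$ extends to a diffeomorphism $\Psi$ of $\overline\Hb$ which is the identity outside a compact subset of $\Hb$. We fix such a $\Psi$.

\medskip
\noindent\textbf{Level lines.}
Our Gaussian free fields (GFF) have covariance $\sim-\frac1{2\pi}\log|z-w|$, so that $\lambda=\sqrt{\pi/8}$. Boundary values are piecewise constant with finitely many changes. To \emph{raise} them means to add the corresponding nonnegative bounded harmonic function to the field.

\begin{proposition}[\cite{SS,WW}, {\cite[Lemma 2.1]{MW}}]\label{P:level}
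Let $\phi$ be a GFF in $\Hb$ with boundary value $u-\lambda\rho(x)$ at $x<0$ and $u+2\lambda+\lambda\rho(x)$ at $x>0$, where $\rho(x)$ is the total weight of the force points between $0$ and $x$. Then $\phi$ determines a simple curve $\eta$ from $0$, its level line with values $(u,u+2\lambda)$. It is an $\mathrm{SLE}_4$ with these force points, defined up to its continuation threshold.
\begin{enumerate}[(i)]
\item Given $\eta$ up to a stopping time, $\phi$ is a GFF in each complementary component. The boundary values are $u$ on the left of $\eta$, $u+2\lambda$ on its right, and unchanged on $\R$.
\item The conditional mean of $\phi$ at $z$ is a martingale with quadratic variation $\frac1{2\pi}\log(\CR_0/\CR_t)$, where $\CR_t$ is the conformal radius of the remaining domain seen from $z$.
\item The curve does not touch an open interval on which $\rho\ge0$. If $\rho(0^-)\in(-2,0)$, it touches the negative axis at arbitrarily small positive times.
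\end{enumerate}
\end{proposition}

\noindent\textbf{First passage sets.}
Let $\phi$ be a GFF with nonnegative boundary values in a simply connected domain $D$. We write $A(\phi)$ for the intersection with $D$ of its first passage set of level $0$. Informally, this is the set of points joined to $\partial D$ by a path on which $\phi\ge0$.

\begin{proposition}[{\cite[Section 4]{ALS1}, \cite[Section 5.1]{ALS2}}]\label{P:FPS}
\begin{enumerate}[(i)]
\item $A(\phi)$ is a relatively closed set, determined by $\phi$ in a conformally invariant way. It is empty if the boundary values vanish.
\item Raising the boundary values enlarges $A(\phi)$.
\item Let $\eta$ be a level line with nonnegative values, possibly stopped at a stopping time. For each component $O$ of $D\setminus\eta$, we have $A(\phi)\cap O=A(\phi|_O)$.
\item Suppose that $D=\D$ and that the boundary value is a constant $v>0$. Take a Poisson process of Brownian excursions, with intensity $v^2/2$ times the excursion measure, and an independent loop soup with $c=1$. Then $A(\phi)$ has the law of the closure in $\D$ of the union of the clusters that contain an excursion.
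\end{enumerate}
\end{proposition}

Property (iii) is a consequence of the uniqueness theorem of \cite{ALS1}. The first passage set is the unique local set, attached to the boundary, on which the field is a positive measure and outside which it has zero boundary values. A level line carries no mass, so its union with the first passage sets of the complementary components has these properties.

We can now state the version of Theorem \ref{T:intro} for the free field.

\begin{theorem}\label{T:main}
Let $T$ be a tube and let $\phi$ be a GFF in $\D$ with constant boundary value $v\ge0$. Almost surely, $A(\phi)$ contains no continuum which is $T$-free in $\D$.
\end{theorem}

The induction concerns the following weaker property.

\begin{definition}
Fix a tube $T$ and let $\phi$ be as in Theorem \ref{T:main}. We say that $(H_v)$ holds if, almost surely, for every $r>0$, the $T$-free continua in $A(\phi)$ of diameter at least $r$ stay at a distance bounded below from $\partial\D$.
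\end{definition}

By Proposition \ref{P:FPS}, $(H_0)$ holds, and $(H_v)$ implies $(H_{v'})$ for $0\le v'\le v$.

\subsection{Loewner chains}

Consider a curve in $\overline\Hb$ started from $0$, with driving function $W$ and Loewner maps $g_t$. Let $V_t$ be the image of the leftmost real point of the hull and, as long as $1$ is not swallowed, let
\[
U_t=g_t(1),\qquad Y_t=U_t-W_t .
\]

\begin{lemma}\label{L:Loewner}
Let $m=\sup_{s\le t}|W_s|$ and $r=4\max(m,\sqrt t)$.
\begin{enumerate}[(i)]
\item The hull at time $t$ lies in the closed disc of radius $r$ about $0$, and $|g_t(z)-z|\le3r$.
\item We have $-m-2\sqrt t\le V_t\le0$ and $1\le U_t\le\max(m,1)+2\sqrt t$.
\item Let $\gamma$ be a simple curve which meets $\R$ only at $0$. If the driving functions of curves $\eta^n$ converge uniformly on $[0,t]$ to that of $\gamma$, then $\eta^n\to\gamma$ in the Hausdorff distance, and the Loewner maps converge uniformly on compact subsets of $\overline\Hb\setminus\gamma$.
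\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite[Lemma 4.13 and Corollary 3.44]{Law}. Part (ii) follows by comparing the Loewner equation with $y'=2/y$. For (iii), continuous dependence for the Loewner equation gives the convergence of the maps, and shows that each neighbourhood of $\gamma$ eventually contains $\eta^n$. A subsequential Hausdorff limit is thus an initial subarc of $\gamma$. Its half-plane capacity is at least that of $\gamma$, so it is $\gamma$.
\end{proof}

\section{Conditioning on a portion of a level line}\label{S:conditioning}

Throughout this section we fix a tube $T$ and a height $v$ for which $(H_v)$ holds. We first show that any boundary arc of height $v$ is a wall for $T$-free continua.

\begin{lemma}\label{L:wall}
Let $g:D\to\Hb$ be a conformal map and let $J\subset\R$ be a bounded open interval. Let $\phi$ be a GFF in $D$ whose boundary values lie in $[0,v+2\lambda]$ and equal $v$ on the arc corresponding to $J$. Almost surely, the following holds. If $C$ is a continuum such that every continuum in $C\cap D$ lies in $A(\phi)$ and is $T$-free in $D$, then $g(C\cap D)$ has no limit point in $J$.
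\end{lemma}

\begin{proof}
Transfer the field to $\Hb$ and raise its values outside $J$ to $v+2\lambda$. The level line which joins the endpoints of $J$, with value $v$ on the side facing $J$, is an ordinary $\mathrm{SLE}_4$. The Jordan domain $O$ between this curve and $J$ has constant boundary value $v$ and contains a half-disc around each point of $J$. We claim that, almost surely,
\begin{equation}\label{E:star}
\begin{gathered}
\text{no sequence of $T$-free continua in $A(\phi)$, with diameters bounded below,}\\
\text{has points converging to a point of $J$.}
\end{gathered}
\end{equation}
Indeed, by boundary bumping, such continua would have subcontinua with the same properties inside a fixed half-disc contained in $O$. These lie in $A(\phi|_O)$. The Riemann map of $O$ is a homeomorphism of the closures, so this contradicts $(H_v)$.

Suppose now that $z_j\in C\cap D$ and $g(z_j)\to x\in J$. Then $C\not\subset D$, so each $z_j$ belongs to an increasing sequence of continua in $C\cap D$ that leave every compact subset of $D$. Fix a closed half-disc $\Delta$ centred at $x$ whose base lies in $J$. If, for some $j$, the images of all these continua stay in $\Delta$, they approach the base of $\Delta$ and contradict \eqref{E:star}. Otherwise, for each $j$, one of them leaves $\Delta$, and these contradict \eqref{E:star} as well.
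\end{proof}

\paragraph{The exploration}
Let $a\in(0,1/4)$ and $w=v+2\lambda a$. A \emph{configuration} consists of a domain $D\subset\Hb$, a conformal map $g:D\to\Hb$ with $g(z)-z\to0$ at infinity, a compact interval $I\subset\R$, and a GFF in $D$ with boundary value $v+2\lambda$ on $g^{-1}(I)$ and $w$ elsewhere. Its \emph{normalised coordinates} are obtained by applying $g$ and then the increasing affine map that sends $I$ to $[0,1]$.

In these coordinates, the level line from $0$ with values $(v,v+2\lambda)$ has a force point of weight $-2a$ at $0^-$ and one of weight $2a-2$ at $1$. Thus, for a standard Brownian motion $\xi$,
\begin{equation}\label{E:SDE}
W_t=2\xi_t+\int_0^t\frac{-2a}{W_s-V_s}\,ds+\int_0^t\frac{2a-2}{W_s-U_s}\,ds .
\end{equation}
Given $t_*>0$ and $K>1$, we stop the curve at
\[
\sigma=t_*\wedge\inf\{t:\ Y_t=1/K\ \text{ or }\ U_t-V_t=K\}.
\]
After mapping out the curve, the boundary values in the unbounded component are $v$ on $(V_\sigma,W_\sigma)$, $v+2\lambda$ on $(W_\sigma,U_\sigma)$ and $w$ elsewhere. We raise the first of these to $w$. The result is a new configuration, whose interval corresponds to $[W_\sigma,U_\sigma]$ and is $Y_\sigma$ times as long as $I$.

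We call this operation a \emph{left move}. A \emph{right move} is its mirror image, started from the other endpoint of the interval. A \emph{round} is a left move with $t_*=t_1$ followed by a right move with $t_*=t_2$.

\begin{lemma}\label{L:moment}
For $t\le\sigma$,
\begin{equation}\label{E:Y}
Y_t=1-2\xi_t+a(U_t-V_t-1).
\end{equation}
In particular $K^{-1}\le Y_\sigma\le K$ and $\E[Y_\sigma]\le1+aK$.
\end{lemma}

\begin{proof}
The Loewner equation for $V$ and $U$ turns \eqref{E:SDE} into $W=2\xi+aV+(1-a)(U-1)$, which is \eqref{E:Y}. The bounds follow from the definition of $\sigma$ and from optional stopping.
\end{proof}

Identity \eqref{E:Y} expresses the conservation of the conditional mean of the field, seen from infinity.

Let $\eta_1$ and $\eta_2$ be the two curves of a round, both drawn in the normalised coordinates of the configuration at the start of the round. The \emph{neck event} $N$ is the event that
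\[
\Psi^{-1}(\eta_1)\subset\{|\Re z|<1/4\},\qquad \Psi^{-1}(\eta_2)\subset\{|\Re z-1|<1/4\},
\]
and that both $\Psi^{-1}(\eta_1)$ and $\Psi^{-1}(\eta_2)$ reach imaginary part $5/2$. The next result is a version of the support argument of \cite[Section 2]{MW} which is uniform as $a\to0$.

\begin{proposition}\label{P:steer}
There exist $t_1,t_2,p,a_0>0$ and $K>1$, depending only on $T$ and $\Psi$, such that $\P(N)\ge p$ for all $a\le a_0$.
\end{proposition}

\begin{proof}
Consider the disjoint simple curves $\gamma_1=\Psi([0,3i])$ and $\gamma_2=\Psi([1,1+3i])$. Let $t_1$ be the Loewner duration of $\gamma_1$ and let $W^1,U^1,Y^1$ be the associated functions. Map out $\gamma_1$, and apply the orientation-reversing similarity of $\Hb$ which sends $U^1_{t_1}$ to $0$ and $W^1_{t_1}$ to $1$. This turns $\gamma_2$ into a simple curve started from $0$, which defines $t_2,W^2,U^2,Y^2$. Choose $K$ such that, for $k=1,2$,
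\[
\min Y^k>2/K,\qquad 2\big(\max|W^k|+1+2\sqrt{t_k}\big)<K .
\]

Let $\xi^k$ be the Brownian motion of the $k$-th move, continued independently after $\sigma$. Suppose that
\begin{equation}\label{E:tube}
|1-2\xi^k_t-Y^k_t|\le\delta\qquad\text{for all }t\le t_k\text{ and }k=1,2 .
\end{equation}
By \eqref{E:Y}, in the $k$-th move we have $|Y-Y^k|\le\delta+aK$ up to time $\sigma$. Since $U_t=1+2\int_0^tds/Y_s$ and $W=U-Y$, it follows that $|W-W^k|=O(\delta+a)$ up to time $\sigma$. When $\delta$ and $a$ are small, this gives $Y_\sigma>1/K$ and, by Lemma \ref{L:Loewner}(ii), $U_\sigma-V_\sigma<K$. Hence $\sigma=t_k$.

By Lemma \ref{L:Loewner}(iii), on the event \eqref{E:tube} the curves $\eta_1$ and $\eta_2$ converge uniformly in the Hausdorff distance to $\gamma_1$ and $\gamma_2$ as $\delta,a\to0$. For $\eta_2$ we also use the convergence of the first Loewner map near $\gamma_2$, extended across $\R$ by reflection. We can therefore fix $\delta$ and $a_0$ such that \eqref{E:tube} implies $N$ whenever $a\le a_0$. As $\xi^1$ and $\xi^2$ are independent Brownian motions, \eqref{E:tube} has a probability $p>0$ which does not depend on $a$.
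\end{proof}

\section{Proof of Theorems \ref{T:intro} and \ref{T:main}}\label{S:proof}

In Section \ref{SS:reduction} we deduce all our results from Theorem \ref{T:height} below. That theorem is proved in Section \ref{SS:moment}.

\subsection{Reduction}\label{SS:reduction}

\begin{theorem}\label{T:height}
For every tube $T$, property $(H_v)$ holds for all $v\ge0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}, assuming Theorem \ref{T:height}]
Fix distinct points $z,z'\in\D$. Choose a boundary arc whose harmonic measure is $(1+\theta)/2>1/2$ from $z$, and is less than $1/2$ from $z'$. For $M\ge\lambda$, raise the boundary value on this arc to $v+2M$. Let $\eta$ be the level line between its endpoints with values $(v+M-\lambda,v+M+\lambda)$. Both of its weights equal $M/\lambda-1\ge0$, so it cuts $\D$ into two Jordan domains, a low one and a high one.

Let $h_t$ be the conditional mean of the raised field at $z$, minus $v+M$, so that $h_0=\theta M$. Let $\tau$ be the time at which $\eta$ hits $\overline{B(z,r)}$, or its terminal time if it does not. By the Beurling estimate, we can fix $r$, independently of $M$, such that hitting the ball implies $h_\tau\le\lambda+\theta M/2$. If $\eta$ misses the ball and leaves it in the low domain, then $h_\tau\le-\lambda$. By Proposition \ref{P:level}(ii), the variance of $h_\tau$ is at most $\frac1{2\pi}\log(1/r)$. Chebyshev's inequality shows that $B(z,r)$ lies in the high domain with probability $1-O(M^{-2})$. Similarly, a fixed ball $B(z',r')$ lies in the low domain $O$ with probability $1-O(M^{-2})$.

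On these two events, suppose that a $T$-free continuum in $A(\phi)$ meets both balls. It meets $O$ and is not contained in $O$. It therefore has subcontinua in $O$ which contain a common point and approach $\partial O$. Raising the boundary values in $O$ to the constant $v+M-\lambda$, we contradict $(H_{v+M-\lambda})$.

Letting $M\to\infty$, we find that almost surely no $T$-free continuum in $A(\phi)$ meets both balls. Countably many such pairs of balls cover all pairs of distinct points of $\D$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}, assuming Theorem \ref{T:main}]
We first show that every continuum in $A(\phi)$ is universal. Fix a continuum $S$ and $\eps>0$. The $\eps$-neighbourhood of $S$ is open and connected, so it contains a smooth simple arc through an $\eps$-net of $S$. Thicken this arc slightly into a smooth image $T_0$ of $Q$, whose horizontal slices have small diameter. Every continuum in $T_0$ that joins its ends meets all these slices, and so is within Hausdorff distance $2\eps$ of $S$.

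For small $\delta$, the set $T=i+\delta T_0$ is a tube. By Koebe's distortion theorem, every univalent map $f$ on $\Hb$ satisfies
\[
f(i+\delta\zeta)=f(i)+\delta f'(i)\big(\zeta+O(\delta)\big)\qquad\text{uniformly in }f\text{ and }\zeta\in T_0 .
\]
Thus, for $\delta$ small enough, any set that crosses some $f(T)$ contains a continuum with a similar copy within distance $3\eps$ of $S$. It remains to apply Theorem \ref{T:main} for a countable dense family of continua $S$ and for rational $\eps$.

By Proposition \ref{P:FPS}(iv), for almost every Brownian excursion in $\D$, all continua of $\D$ in its trace are universal. After hitting $\overline{B(0,1/2)}$, an excursion continues as a Brownian motion. The property therefore holds for Brownian motion stopped when it has moved by $1/4$, and by scaling for $\Pc([0,n])$, for every $n$. By Baire's theorem and boundary bumping, a continuum in $\Pc([0,\infty))$ has a subcontinuum in some $\Pc([0,n])$. It is therefore universal.

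Finally, given a loop soup with $c=1$, each of its clusters is hit by the independent excursions with positive probability. On this event, its closure in $\D$ lies in the set described in Proposition \ref{P:FPS}(iv). This proves the second statement for $c=1$, and the case $c<1$ follows by inclusion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:intro}]
Let $C$ be a continuum in the trace, and choose $C'\subset C$ and a similarity $s$ such that $s(C')$ is within distance $\eps\le1/100$ of the unit circle.

Suppose that $C$ is directed. After a rotation, the direction for $s(C)$ is vertical. Consider the upward rays from two points of $[-1/2,1/2]$ at distance at least $1/4$. If both missed $s(C')$, they would disconnect it. The same holds for downward rays. So there is an open interval of abscissae for which the vertical line meets $s(C')$ both above $1/2$ and below $-1/2$. Then $s(C)$ has an interior point, which is impossible because the trace has zero area.

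Suppose that $C$ is an arc. A continuous determination of the argument on the arc $s(C')$ has a range of length at least $2\pi-O(\eps)$. Hence $s(C')$ has a subarc of diameter at least $1$ whose endpoints are at distance $O(\eps)$. As $\eps$ is arbitrary, $C$ is not a quasi-arc. This proves (i).

For (ii), couple the rescaled walks so that they converge almost surely to a Brownian motion on $[0,1]$. If $\limsup\ell_n/\sqrt n>0$, a subsequence of rescaled paths with no left step converges in the Hausdorff distance to a continuum in the trace. Two points of the limit on the same vertical line are joined within that line, by a limit of the intervening subpaths. The limit is thus directed, contradicting (i).
\end{proof}

\subsection{First moment -- Proof of Theorem \ref{T:height}}\label{SS:moment}

Assume $(H_v)$, and start from the configuration with $D=\Hb$, $I=[0,1]$ and field $\phi$. Fix $L>1$. Call a continuum \emph{admissible} if it lies in $A(\phi)$, is $T$-free in $\Hb$, and contains a point of modulus at least $L$. Say that a configuration $(D,g,I)$ is \emph{reached} if there are admissible continua $C_j\subset D$ with $\dist(g(C_j),I)\to0$. Let $E_L$ be the event that the initial configuration is reached.

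\begin{proposition}\label{P:tail}
There exist $a\in(0,1/4)$, $q>1$ and $C_0<\infty$, which do not depend on $v$, such that $\P(E_L)\le C_0L^{-q}$ for all $L>1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:height}, assuming Proposition \ref{P:tail}]
Since $(H_0)$ holds and $a$ does not depend on $v$, it suffices to show that $(H_v)$ implies $(H_w)$ for $w=v+2\lambda a$.

Consider a GFF in $\D$ with boundary value $w$, and fix $r>0$. Cover $\partial\D$ by $n$ closed arcs of equal length. Suppose that $T$-free continua of diameter at least $r$ in the first passage set come arbitrarily close to $\partial\D$. Then a sequence of them approaches a point of one of these arcs and, for large $n$, each of them has a point at distance at least $r/4$ from that arc. Raise the boundary value on the arc to $v+2\lambda$. Map $\D$ to $\Hb$, sending the arc to $[0,1]$ and the point opposite to its midpoint to infinity. In these coordinates $E_{crn}$ occurs, for an absolute constant $c>0$. The probability in question is thus at most $nC_0(crn)^{-q}$, which tends to $0$ as $n\to\infty$.
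\end{proof}

Proposition \ref{P:tail} rests on two lemmas. We state them and deduce the proposition before giving their proofs. By Proposition \ref{P:FPS}(ii) and (iii), at every stage of the exploration, the part of $A(\phi)$ in the current domain lies in the first passage set of the current field. Lemma \ref{L:wall} therefore applies, conditionally on the past, to all admissible continua and to the outer side of each curve, before the values there are raised.

\begin{lemma}\label{L:propagate}
Almost surely, if a configuration is reached and the next move removes no point of modulus at least $L$, then the next configuration is reached.
\end{lemma}

\begin{lemma}\label{L:neck}
Suppose that the configuration at the start of a round is reached, and that in its normalised coordinates all points of modulus at least $L$ are sent outside $\Psi([-1,2]\times[0,2])$. Then, almost surely, the neck event does not occur in that round.
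\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:tail}]
Take $t_1,t_2,K,p,a_0$ from Proposition \ref{P:steer}. Let $R_n$ be the factor by which the length of the interval is multiplied in round $n$, and let $N_n$ be the neck event of that round. The pairs $(R_n,\mathbf 1_{N_n})$ are i.i.d. Lemma \ref{L:moment} gives $K^{-2}\le R_1\le K^2$ and $\E[R_1]\le(1+aK)^2$. We fix $a\le a_0$ in $(0,1/4)$ so small that
\[
\E[R_1\mathbf 1_{N_1^c}]\le(1+aK)^2-pK^{-2}\le1-\frac p{2K^2},
\]
and then $q>1$ so close to $1$ that
\[
\E[R_1^q\mathbf 1_{N_1^c}]\le K^{2(q-1)}\Big(1-\frac p{2K^2}\Big)=:\vartheta<1 .
\]
Let $M_n=R_1\cdots R_n$, with $M_0=1$, and let $n_*+1$ be the first round in which the neck event occurs. By Minkowski's inequality, $Z=M_0+\dots+M_{n_*}$ satisfies
\begin{equation}\label{E:Z}
\E[Z^q]^{1/q}\le\sum_{n\ge0}\vartheta^{n/q}<\infty .
\end{equation}

In the normalised coordinates of a move, $|W|\le K$ and the duration is at most $\max(t_1,t_2)$. By Lemma \ref{L:Loewner}(i), there is a constant $C_1$ with the following property, where distances are measured after applying the current map $g$. Round $n+1$ only removes points within distance $C_1M_n$ of the interval, and it decreases the distance from any other point to the current interval by at most $C_1M_n$. We take $C_1$ large enough that $\Psi([-1,2]\times[0,2])$ lies within distance $C_1$ of $[0,1]$.

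Suppose that $L>1+C_1Z$. For each $n\le n_*$, the points of modulus at least $L$ are then at distance more than $C_1M_n$ from the interval after $n$ rounds. On $E_L$, Lemma \ref{L:propagate} shows that the configuration after $n_*$ rounds is reached, and Lemma \ref{L:neck} then excludes $N_{n_*+1}$. This is a contradiction. Hence $\P(E_L)\le\P(1+C_1Z\ge L)$, and we conclude by \eqref{E:Z} and Markov's inequality. None of the constants involves $v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:propagate}]
By symmetry we consider a left move, in normalised coordinates. Let $\eta$ be its curve, $D'$ the unbounded component of $\Hb\setminus\eta$, and $g=g_\sigma$. We drop the index $\sigma$ from $V$, $W$ and $U$. By Proposition \ref{P:level}(iii), the last point $x_1$ at which $\eta$ touched $\R$ is negative. The map $g^{-1}$ extends continuously to $\overline\Hb$. It sends $(-\infty,V]$ onto $(-\infty,x_1]$, the interval $[V,W]$ onto the last excursion of $\eta$ away from $\R$, and $[U,\infty)$ onto $[1,\infty)$.

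Let $C_j$ be admissible continua which approach $[0,1]$. By assumption, each has a point in $D'$ which corresponds to a point of modulus at least $L$.

Suppose that some $C_j$ meets $\eta$. By boundary bumping, it has admissible subcontinua in $D'$ whose images under $g$ approach a real point $x$. Since $g^{-1}(x)\in C_j$ is not real, $x\in(V,U)$. By Lemma \ref{L:wall}, $x\notin(V,W)$. Thus $x\in[W,U]$, as required.

If no $C_j$ meets $\eta$, they all lie in $D'$. Choose $z_j\in C_j$ with $\dist(z_j,[0,1])\to0$. Every limit point of $g(z_j)$ has its preimage in $[0,1]$, so by the description of $g^{-1}$ it belongs to $[W,U]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:neck}]
We use the normalised coordinates at the start of the round, composed with $\Psi^{-1}$, so that $T$ becomes $Q$. Suppose that $N$ occurs. Stop $\eta_1$ at the first time $\tau$ at which its imaginary part is $5/2$, and let $e_1$ be its last excursion away from $\R$ before $\tau$. Define $e_2$ from $\eta_2$ in the same way. The arc $e_1$ starts to the left of $0$ and the arc $e_2$ starts to the right of $1$. Both are therefore at distance more than $2\delta$ from $[0,1]$, for some $\delta\in(0,1)$. Choose an admissible continuum $C$ with a point $z$ within distance $\delta$ of $[0,1]$.

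Map out $\eta_1[0,\tau]$. The left side of $e_1$ becomes the interval $(V_\tau,W_\tau)$, which has boundary value $v$. By Lemma \ref{L:wall}, the image of $C$ has no limit point in this interval. It has none at $V_\tau$ either, because $C$ is a compact subset of $\Hb$. Choose $x\in(V_\tau,W_\tau)$ corresponding to a point of $e_1$ with imaginary part greater than $2$. For small $\eps$, the polygonal path with vertices
\[
V_\tau-\eps,\qquad V_\tau-\eps+i\eps,\qquad x+i\eps
\]
misses the image of $C$. As $\eps\to0$, its preimage converges to a subset of $e_1$. Stopping this preimage when it first reaches imaginary part $2$, we obtain an arc $\beta_1$ which starts on the negative axis, lies in $\{|\Re z|<1/2\}$, misses $C$, and is at distance more than $\delta$ from $[0,1]$. The same construction, in the domain in which $\eta_2$ is drawn, gives an arc $\beta_2$ in $\{|\Re z-1|<1/2\}$, starting to the right of $1$, with the same last two properties.

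The arcs $\beta_1$ and $\beta_2$, together with $\R$ and $\R+2i$, bound a region which contains $z$ and lies in $[-1,2]\times[0,2]$. The continuum $C$ has a point outside this region, and can meet its boundary only on $\R+2i$. By boundary bumping, $C$ has a subcontinuum in the closed region joining $z$ to $\R+2i$. Applying boundary bumping once more, we find a subcontinuum in $Q$ which meets both horizontal sides. So $C$ crosses $T$ in the normalised coordinates. The inverse of the normalising map is a univalent map from $\Hb$ into $\Hb$, and this contradicts the fact that $C$ is $T$-free.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991), 817--835.
\bibitem{ALS1} J. Aru, T. Lupu and A. Sep\'ulveda. First passage sets of the 2D continuum Gaussian free field. \emph{Probab. Theory Related Fields} 176 (2020), 1303--1355.
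\bibitem{ALS2} J. Aru, T. Lupu and A. Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375 (2020), 1885--1929.
\bibitem{APP} J. Aru, L. Papon and E. Powell. Thick points of the planar GFF are totally disconnected for all $\gamma\ne0$. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Bur} K. Burdzy. Percolation dimension of fractals. \emph{J. Math. Anal. Appl.} 145 (1990), 282--288.
\bibitem{Cai} G. Cai. The Brownian loop-catcher. arXiv:2607.18070, 2026.
\bibitem{Cha} L. Chayes. On the absence of directed fractal percolation. \emph{J. Phys. A} 28 (1995), L295--L301.
\bibitem{CPP} L. Chayes, R. Pemantle and Y. Peres. No directed fractal percolation in zero area. \emph{J. Stat. Phys.} 88 (1997), 1353--1362.
\bibitem{Hir} M. W. Hirsch. \emph{Differential Topology}. Springer, 1976.
\bibitem{JLQ} A. Jego, T. Lupu and W. Qian. The height gap of planar Brownian motion is $5/\pi$. arXiv:2403.03040, 2024.
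\bibitem{Law} G. F. Lawler. \emph{Conformally Invariant Processes in the Plane}. Amer. Math. Soc., 2005.
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner. The dimension of the planar Brownian frontier is $4/3$. \emph{Math. Res. Lett.} 8 (2001), 401--411.
\bibitem{MW} J. Miller and H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167 (2017), 45--105.
\bibitem{MP} P. M\"orters and Y. Peres. \emph{Brownian Motion}. Cambridge University Press, 2010.
\bibitem{Nad} S. B. Nadler. \emph{Continuum Theory: An Introduction}. Marcel Dekker, 1992.
\bibitem{Pem} R. Pemantle. The probability that Brownian motion almost contains a line. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 147--165.
\bibitem{Per} Y. Peres. Intersection-equivalence of Brownian paths and certain branching processes. \emph{Comm. Math. Phys.} 177 (1996), 417--434.
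\bibitem{SS} O. Schramm and S. Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013), 47--80.
\bibitem{WW} M. Wang and H. Wu. Level lines of Gaussian free field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} 127 (2017), 1045--1124.
\bibitem{Zhan} D. Zhan. Loop-erasure of planar Brownian motion. \emph{Comm. Math. Phys.} 303 (2011), 709--720.
\end{thebibliography}
}

\end{document}
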